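\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nh}{\nabla_{\mathbb{H}}}
\newcommand{\Dh}{\Delta_{\mathbb{H}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A dichotomy for stable nonlocal phase transitions\\ in the Heisenberg group $\h$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a nonconstant bounded solution of $(-\Dh)^sv=f(v)$ in the first Heisenberg group, $s\in(0,1]$, is stable if and only if it is a strictly monotone function of one horizontal coordinate or is strictly monotone along the centre. Nothing is assumed on its energy or its level sets, and only smoothness is assumed on $f$. The level sets are minimal surfaces exactly in the first case, and the second case occurs for every $f$ that admits a nonconstant stable solution. We also find the exact order of growth of the energy of all nonconstant bounded stable solutions. The main tool is an estimate for the second variation along contact flows.
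\end{abstract}

\section{Introduction}

This paper is about bounded stable solutions of
\begin{equation}\label{eq}
(-\Dh)^sv=f(v)\quad\text{in }\h,
\end{equation}
where $\h$ is the first Heisenberg group, $s\in(0,1]$, and $f\in C^{1,\gamma}(\R)$ with $\max\{0,1-2s\}<\gamma<1$. Points are written $x=(z,x_3)$ with $z=(x_1,x_2)$. The horizontal fields $X,Y$, the vertical field $T=[X,Y]$ and the gauge $\rho$ are recalled in Section~2.

In Euclidean space, De Giorgi's conjecture leads one to expect that stable solutions in low dimension depend on a single variable. In $\R^2$ this holds for every $f$; see \cite{AC,FSV} for $s=1$ and \cite{CS,SiV} for $s<1$. For the local Allen--Cahn equation it has recently been announced in $\R^3$ \cite{CFFFS,LLW} and in $\R^7$ \cite{OAI}.

In $\h$, and for $s=1$, Birindelli and Prajapat \cite{BP} proved one-dimensional symmetry under uniform limits in a horizontal direction. Birindelli and Lanconelli \cite{BL} constructed solutions that increase in $x_3$ and are not one-dimensional, for odd bistable $f$. Ferrari and Valdinoci \cite{FV} gave a criterion for the level sets of a stable solution to be minimal. Related nonexistence and flatness results are in \cite{BFV,Faz,FP}.

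L\'opez and Sire \cite{LS} extended this criterion to $s<1$. To state their result, we attach to a function $g$, on the set $\{\nh g\ne0\}$, the normal, the tangent and the mean curvature of its level sets:
\[
\nu=\frac{(Xg,Yg)}{|\nh g|},\qquad \tau=\frac{(Yg,-Xg)}{|\nh g|},\qquad h=X\nu_1+Y\nu_2 .
\]
Let $u(x,y)$, $y\ge0$, be the Poisson lifting of $v$, so that $u(\cdot,0)=v$, and let
\[
\eta(R)=\int_{\{\rho(x)^2+y^2<R^2,\ y>0\}}4y^{1-2s}|\nh u|^2(|z|^2+y^2)\,dx\,dy .
\]
For $s=1$ we put instead $\eta(R)=\int_{\{\rho<R\}}4|z|^2|\nh v|^2$. By \cite[Theorem~1.7]{LS}, the level sets of a bounded stable solution have $h=0$ if two conditions hold. The first is the sign condition
\begin{equation}\label{sign}
\langle T\nu,\tau\rangle\ge0\quad\text{on }\{\nh g\neq0\},
\end{equation}
for $g=u(\cdot,y)$ and every $y>0$. The second is the growth condition
\begin{equation}\label{growth}
\liminf_{R\to\infty}\frac1{\log^2R}\Big(\int_{\sqrt R}^R\frac{\eta(r)}{r^5}\,dr+\frac{\eta(R)}{R^4}\Big)=0 .
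\end{equation}
We describe the stable solutions when neither condition is assumed, and we determine what each condition implies alone.

Let $L=(-\Dh)^s$, let $\cB$ be the bilinear form of $L$, and let $\cD(\cdot\,;\Omega)$ be the corresponding Dirichlet energy in $\Omega$ (see Subsection~2.2). Fix $G$ with $G'=-f$.

\begin{definition}
\begin{enumerate}[(I)]
\item A \emph{bounded solution} is a function $v\in L^\infty(\h)$ with $\int vL\xi=\int f(v)\xi$ for all $\xi\in C_0^\infty(\h)$.
\item It is \emph{stable} if $Q(\xi):=\cB(\xi,\xi)-\int f'(v)\xi^2\ge0$ for all such $\xi$.
\item It is a \emph{layer} if $v(x)=q(e\cdot z)$ with $e\in\R^2$, $|e|=1$ and $q'>0$. It is \emph{vertically monotone} if $Tv>0$ everywhere or $Tv<0$ everywhere.
\end{enumerate}
\end{definition}

The following inequality takes the place of the geometric Poincar\'e inequality of \cite{FV,LS}. Here $B_R=\{\rho<R\}$, and $\delta_R$ is the group dilation.

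\begin{theorem}\label{thmA}
Let $\psi\in C_0^\infty(B_2)$ and $\psi_R=\psi\circ\delta_{1/R}$. For every bounded solution $v$ of \eqref{eq} and every $R>0$,
\begin{equation}\label{contact}
Q\big(\psi_R\,Tv+Y\psi_R\,Xv-X\psi_R\,Yv\big)\le\frac{C}{R^4}\Big(\cD(v;B_{2R})+\int_{B_{2R}}|G(v)|\Big),
\end{equation}
where $C$ depends only on $\psi$ and $s$.
\end{theorem}

\begin{remark}
The plain cut-off $\psi_RTv$ gains only a factor $R^{-2s}$. The two horizontal terms turn $\psi_RT$ into a contact vector field and improve the factor to $R^{-4}$. Since $|B_R|=cR^4$, the right-hand side of \eqref{contact} stays bounded for every bounded solution.
\end{remark}

Our main result follows from this estimate.

\begin{theorem}\label{thmB}
A nonconstant bounded solution of \eqref{eq} is stable if and only if it is a layer or is vertically monotone.
\end{theorem}

To our knowledge this is new also for $s=1$. It parallels the classification of complete stable $C^2$ area-stationary surfaces in \cite{HRR}, all of which are vertical planes or graphs over the $z$-plane.

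The next theorem removes \eqref{growth} from the result of \cite{LS} and strengthens its conclusion. It also shows that \eqref{sign} is necessary for that conclusion.

\begin{theorem}\label{thmC}
For a bounded stable solution $v$ of \eqref{eq}, the following are equivalent:
\begin{enumerate}[(a)]
\item $v$ is a constant or a layer;
\item the level sets of $v$ satisfy $h=0$ on $\{\nh v\ne0\}$;
\item \eqref{sign} holds for $g=v$, or, when $s<1$, for $g=u(\cdot,y)$ with a single $y>0$.
\end{enumerate}
\end{theorem}

If \eqref{sign} is dropped instead, the optimal growth condition involves
\[
\Lambda(R)=\begin{cases}R^{4-2s}&\text{if }s<1/2,\\ R^3\log R&\text{if }s=1/2,\\ R^3&\text{if }s>1/2.\end{cases}
\]

\begin{theorem}\label{thmD}
Let $v$ be a nonconstant bounded stable solution of \eqref{eq}. There are $c,C>0$ such that, for all large $R$,
\[
cR^2\Lambda(R)\le\eta(R)\le CR^2\Lambda(R).
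\]
In particular, a bounded stable solution is constant if and only if $\liminf_{R\to\infty}\eta(R)/(R^2\Lambda(R))=0$.
\end{theorem}

Since $R^2\Lambda(R)\ge R^5$ for large $R$, the only bounded stable solutions that satisfy \eqref{growth} are constants.

One may still hope that stability alone forces the level sets to be minimal. This fails for every $s$ and for every $f$ that admits a nonconstant bounded stable solution.

\begin{theorem}\label{thmE}
The following are equivalent:
\begin{enumerate}[(i)]
\item \eqref{eq} has a nonconstant bounded stable solution;
\item there are zeros $\alpha<\beta$ of $f$ with $G>G(\alpha)=G(\beta)$ in $(\alpha,\beta)$;
\item \eqref{eq} has a bounded vertically monotone solution that depends only on $|z|$ and $x_3$.
\end{enumerate}
The solution in (iii) is stable, and its level sets are not all minimal.
\end{theorem}

\begin{remark}
We do not describe all vertically monotone solutions. The proof of Theorem~\ref{thmB} uses that the homogeneous dimension is four, and it does not cover the higher Heisenberg groups.
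\end{remark}

Several ideas come from earlier work. Savin and Valdinoci \cite{SV1} derived monotonicity from cut-off translations in Euclidean problems with quadratic energy growth. The formula for contact fields is classical \cite{KR}, and contact variations of the perimeter are used in \cite{Go,CKL}. The minimality of monotone solutions goes back to \cite{AAC,JM}. Our density argument adapts the comparison method of \cite{CC,SV2}; see \cite{BV} for local double-well energies in $\h$. The ruled structure of minimal surfaces in $\h$, and their behaviour at characteristic points, were studied in \cite{CHMY}.

Section~2 fixes the notation and proves the regularity that we need. Section~3 contains the proof of Theorem~\ref{thmA} and two lemmas on level sets. Section~4 contains the proofs of Theorems~\ref{thmB}--\ref{thmE}.

\section{Preliminaries}

\subsection{The Heisenberg group}

The group $\h$ is $\R^3$ with the product
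\[
x\circ x'=\big(x_1+x_1',\,x_2+x_2',\,x_3+x_3'+2(x_2x_1'-x_1x_2')\big).
\]
We use the left-invariant fields
\[
X=\partial_1+2x_2\partial_3,\qquad Y=\partial_2-2x_1\partial_3,\qquad T=[X,Y]=-4\partial_3,
\]
and write $\nh=(X,Y)$ and $\Dh=X^2+Y^2$. The dilations are $\delta_R(z,x_3)=(Rz,R^2x_3)$. The gauge $\rho(x)=(|z|^4+x_3^2)^{1/4}$ defines the distance $d(x,x')=\rho(x^{-1}\circ x')$, with balls $B_R(x)$.

The word \emph{Lipschitz} refers to $d$, while $C^1$ has its Euclidean meaning. A \emph{test function} is a Lipschitz function with compact support. A \emph{translate} of $g$ is a function $g(x_0\circ\cdot)$. Rotations about the $x_3$-axis are automorphisms that preserve $\Dh$.

Test functions satisfy the Sobolev inequality \cite{GN}
\begin{equation}\label{sob}
\|F\|_{4/3}\le C\|\nh F\|_1 .
\end{equation}
If $A$ is open and connected and $A'\subset A$ is compact, then
\begin{equation}\label{poinc}
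\inf_{m\in\R}\int_{\delta_RA'}|F-m|\le C_{A,A'}\,R\int_{\delta_RA}|\nh F| .
\end{equation}
This follows from the Poincar\'e inequality on balls \cite{GN} by chaining finitely many balls and scaling.

\subsection{Fractional powers of the sub-Laplacian}

Let $H_t$ be the kernel of $e^{t\Dh}$. It is a positive Schwartz function. For $s<1$ put
\[
K(w)=\frac{s}{\Gamma(1-s)}\int_0^\infty H_t(w)\,t^{-1-s}\,dt .
\]
Away from the origin $K$ is smooth and positive. It is homogeneous of degree $-4-2s$ and is invariant under rotations and under $w\mapsto w^{-1}$. We have (see \cite{FF,Fo})
\begin{align*}
Lg(x)&=\mathrm{P.V.}\int\big(g(x)-g(x\circ w)\big)K(w)\,dw,\\
\cB(g,\xi)&=\frac12\iint\big(g(x)-g(x')\big)\big(\xi(x)-\xi(x')\big)K(x^{-1}\circ x')\,dx\,dx' ,
\end{align*}
and we define
\[
\cD(g;\Omega)=\frac14\iint_{(\h\times\h)\setminus(\Omega^c\times\Omega^c)}|g(x)-g(x')|^2K(x^{-1}\circ x')\,dx\,dx' .
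\]
For $s=1$ we set $\cB(g,\xi)=\int\nh g\cdot\nh\xi$ and $\cD(g;\Omega)=\frac12\int_\Omega|\nh g|^2$.

In both cases $\cB(g,g)=\|L^{1/2}g\|_2^2$ for $g\in L^2$, so $\|e^{t\Dh}g-g\|_2^2\le t^s\cB(g,g)$. Hence a family in $L^2$ on which $\|g\|_\infty$ and $\cB(g,g)$ are bounded is precompact in $L^2_{\rm loc}$.

The energy is $E(g;\Omega)=\cD(g;\Omega)+\int_\Omega G(g)$. A pointwise comparison of the integrands gives
\begin{equation}\label{submod}
E(\min\{g_1,g_2\};\Omega)+E(\max\{g_1,g_2\};\Omega)\le E(g_1;\Omega)+E(g_2;\Omega).
\end{equation}

\subsection{The Poisson kernel}

For $s<1$ and $y>0$ let, as in \cite{FF},
\[
P_y=\frac{y^{2s}}{4^s\Gamma(s)}\int_0^\infty e^{-y^2/4t}H_t\,t^{-1-s}\,dt,\qquad g_y(x)=\int g(x')P_y(x'^{-1}\circ x)\,dx' .
\]
The lifting of $v$ is $u(\cdot,y)=v_y$; the subscript does not denote a derivative. The kernel is positive, its left-invariant derivatives are integrable, and
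\begin{equation}\label{Pdecay}
P_y\le Cy^{2s}\rho^{-4-2s},\qquad|\nh P_y|\le Cy^{2s}\rho^{-5-2s}.
\end{equation}
For $g\in L^2$ we have $g_y=\phi(y\sqrt{-\Dh})g$, where $\phi(r)=\Gamma(s)^{-1}\int_0^\infty e^{-t-r^2/4t}t^{s-1}dt$. This function decays exponentially, and $0\le1-\phi(r)\le C\min\{1,r^{2s}\}$. The spectral theorem therefore gives
\begin{equation}\label{spec}
\begin{gathered}
\int_0^\infty\Big(y^{1-2s}\|\nh g_y\|_2^2+y^{-1-2s}\|g_y-g\|_2^2\Big)dy\le C\,\cB(g,g),\\
\|g_y-g\|_2^2\le Cy^{2s}\cB(g,g).
\end{gathered}
\end{equation}
When $s=1$ we agree that $g_y=g$ and that $y$ ranges only over $(1,2)$. Then \eqref{spec} still holds.

\subsection{Regularity theory for \eqref{eq}}

For non-integer $\sigma>0$, let $C^\sigma_\h$ be the Folland--Stein space of functions whose horizontal derivatives of order at most $\lfloor\sigma\rfloor$ are bounded and uniformly H\"older continuous of exponent $\sigma-\lfloor\sigma\rfloor$ with respect to $d$. Put $C^0_\h=L^\infty$. We use the following characterization \cite{Fo2,Sa}. If $\sigma>0$ is not an integer and $k>\sigma/2$ is an integer, then a bounded $g$ lies in $C^\sigma_\h$ if and only if $\|\Dh^ke^{t\Dh}g\|_\infty\le Ct^{\sigma/2-k}$ for $0<t<1$.

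\begin{lemma}\label{reg}
Let $v$ be a bounded solution. Then $v\in C^\sigma_\h$ for some $\sigma>2$, and $Tv\in C_\h^{\sigma'}$ for some $\sigma'>\max\{1,2s\}$. In particular $v$, $Xv$ and $Yv$ are $C^1$. Moreover $L(Tv)=f'(v)Tv$. If $f(v)\equiv0$, then $v$ is constant.
\end{lemma}

\begin{proof}
Let $g,F$ be bounded with $Lg=F$. Since $L$ maps the Schwartz space continuously into $L^1$, we may test this equation with translates of $H_t$. We obtain
\begin{equation}\label{heat}
(-\Dh)^{k+1}e^{2t\Dh}g=\big[(-\Dh)^{1-s}e^{t\Dh}\big](-\Dh)^ke^{t\Dh}F .
\end{equation}
The operator in brackets has a kernel of $L^1$ norm $Ct^{s-1}$. Thus $F\in C^\sigma_\h$ implies $g\in C_\h^{\sigma'}$ for all non-integer $\sigma'\le\sigma+2s$.

If $v\in C^\sigma_\h$, then $f(v)\in C_\h^{\min\{\sigma,1+\gamma\}}$. By iteration, $v\in C^\sigma_\h$ for all non-integer $\sigma<1+\gamma+2s$, and $1+\gamma+2s>2$. Difference quotients in $x_3$ now give $L(Tv)=f'(v)Tv$. Since $f'(v)\in C^\gamma_\h$, a second iteration gives $Tv\in C_\h^{\sigma'}$ for all non-integer $\sigma'<\gamma+2s$. The functions $Xv,Yv$ are $C^1$ because $T$ commutes with $X$ and $Y$.

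If $f(v)\equiv0$, then \eqref{heat} with $k=0$ gives $v=e^{t\Dh}v$. Hence $|\nh v|\le Ct^{-1/2}$ for all $t>0$, and $v$ is constant.
\end{proof}

By mollification, the equation, its linearization and the stability inequality can be used with any test function. If $v$ is a bounded solution and $\xi$ is a test function that vanishes outside a ball $\Omega$, then
\begin{equation}\label{expand}
E(v+\xi;\Omega)-E(v;\Omega)=\frac12\cB(\xi,\xi)+\int\big(G(v+\xi)-G(v)-G'(v)\xi\big).
\end{equation}
Also, every sequence of translates of a bounded stable solution has a subsequence that converges in $C^1_{\rm loc}$ to a bounded stable solution.

\begin{lemma}\label{planar}
A bounded stable solution with $Tv\equiv0$ is a constant or a layer.
\end{lemma}

\begin{proof}
The function $\int H_t(z,x_3)\,dx_3$ is the heat kernel of $\R^2$. Hence $v=v(z)$ solves $(-\Delta)^sv=f(v)$ in $\R^2$. Take $\xi\in C_0^\infty(\R^2)$ and $\chi\in C_0^\infty(\R)$ with $\int\chi^2=1$, and put $\Xi_M(x)=M^{-1/2}\xi(z)\chi(x_3/M)$. Uniformly in $M\ge1$,
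\[
\int|\Xi_M(x\circ w)-\Xi_M(x)|^2dx\le C\min\{1,\rho(w)^2\}.
\]
By dominated convergence, or by direct computation if $s=1$,
\[
0\le\lim_{M\to\infty}Q(\Xi_M)=\|(-\Delta)^{s/2}\xi\|_{L^2(\R^2)}^2-\int_{\R^2}f'(v)\xi^2 .
\]
So $v$ is stable in $\R^2$. A bounded stable solution in $\R^2$ is constant or has the form $q(e\cdot z)$ with $q'>0$. For $s=1$ this is classical; see \cite{AC,FSV}. For $s<1$ it is \cite[Theorem~2.12]{CS}. That theorem assumes stability of the extension, which follows because the extension minimizes the weighted Dirichlet integral for a given trace.
\end{proof}

\section{Analytic and geometric estimates}

Stability is not used in this section.

\subsection{Analytical computations}

Fix $\psi\in C_0^\infty(B_2)$. Let $\Phi_t$ be the flow of
\[
V=\psi T+(Y\psi)X-(X\psi)Y,
\]
and let $J_t$ be its Jacobian determinant. The flow preserves $B_2$ and is the identity outside it. The brackets
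\[
[X,V]=(XY\psi)X-(X^2\psi)Y,\qquad[Y,V]=(Y^2\psi)X-(YX\psi)Y
\]
are horizontal. Therefore $d\Phi_t$ maps horizontal vectors to horizontal vectors.

\begin{lemma}\label{kernel}
Let $s<1$ and $K_t(x,x')=K\big(\Phi_t(x)^{-1}\circ\Phi_t(x')\big)J_t(x)J_t(x')$. Then $|\partial_t^2K_t|\le CK_0$ for $|t|\le1$ and $x\ne x'$.
\end{lemma}

\begin{proof}
If neither point is in $B_2$, then $K_t=K_0$. So we may assume by symmetry that $x\in B_2$. Write $x'=x\circ\omega$ and $w=\Phi_t(x)^{-1}\circ\Phi_t(x\circ\omega)$. This is a smooth function of $(t,x,\omega)$. We claim that for $k=0,1,2$,
\begin{equation}\label{wbound}
|\partial_t^kw_1|+|\partial_t^kw_2|\le C\rho(\omega),\qquad|\partial_t^kw_3|\le C\rho(\omega)^2 .
\end{equation}
At $\omega=0$ we have $w=0$. We also have $\partial_{\omega_1}w_3=\partial_{\omega_2}w_3=0$ there, because $\Phi_t$ and the left translations preserve horizontal vectors. These identities hold for all $t$, so they hold for the $t$-derivatives as well. Taylor's formula in $\omega$ gives \eqref{wbound} when $\rho(\omega)\le4$. When $\rho(\omega)>4$ we have $w=(\Phi_t(x)^{-1}\circ x)\circ\omega$, and \eqref{wbound} follows from the group law.

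The case $k=0$, applied also to $\Phi_{-t}$, shows that $\rho(w)$ and $\rho(\omega)$ are comparable. By homogeneity,
\[
|\partial_1^{j_1}\partial_2^{j_2}\partial_3^{j_3}K(w)|\le C\rho(w)^{-4-2s-j_1-j_2-2j_3}.
\]
The chain rule and \eqref{wbound} give $|\partial_t^kK(w)|\le CK(\omega)$ for $k\le2$. Finally, $J_t$ and its $t$-derivatives are bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The function $v\circ\delta_R$ solves \eqref{eq} with $R^{2s}f$ in place of $f$. The inequality for this function at radius $1$ is \eqref{contact} multiplied by $R^{2s}$. Our constant will not depend on $f$, so we may take $R=1$.

Put $\mathcal E(t)=E(v\circ\Phi_{-t};B_2)$ and change variables by $\Phi_t$. The potential term becomes $\int_{B_2}G(v)J_t$. For $s<1$ the Dirichlet term becomes $\cD(v;B_2)$ with the kernel $K_t$. For $s=1$ it becomes $\frac12\int_{B_2}A_t\nh v\cdot\nh v$, where the matrix $A_t$ is smooth in $(t,x)$ and depends only on $\psi$. Here we use again that $d\Phi_t$ preserves horizontal vectors. In both cases, with Lemma~\ref{kernel} if $s<1$,
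\begin{equation}\label{second}
\mathcal E(t)+\mathcal E(-t)-2\mathcal E(0)\le Ct^2\Big(\cD(v;B_2)+\int_{B_2}|G(v)|\Big)\qquad\text{for }|t|\le1 .
\end{equation}

By Lemma~\ref{reg}, $Vv$ is a test function, and the test functions $(v\circ\Phi_t-v)/t$ converge to it uniformly as $t\to0$. By \eqref{expand} and the lower semicontinuity of $\cB$ in $L^2$,
\[
\liminf_{t\to0}\frac{\mathcal E(t)-\mathcal E(0)}{t^2}\ge\frac12Q(Vv).
\]
Together with \eqref{second}, this proves the theorem.
\end{proof}

\subsection{Geometrical computations}

In this subsection $g$, $Xg$ and $Yg$ are $C^1$, and $\nh g$ is bounded. This covers $g=v$ and $g=u(\cdot,y)$. We put
\[
W=(Yg)X-(Xg)Y,\qquad\cR=\{W\neq0\},
\]
and identify $W$ with $(Yg,-Xg)\in\R^2$. Points outside $\cR$ are called \emph{characteristic}. Direct computation gives
\begin{equation}\label{Wid}
Wg=0,\qquad\operatorname{div}W=Tg,\qquad W(Tg)=|\nh g|^2\langle T\nu,\tau\rangle\ \text{ on }\cR,
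\end{equation}
where $\operatorname{div}$ is the Euclidean divergence. Note that $XTg=TXg$ and $YTg=TYg$ are continuous.

\begin{lemma}\label{flow}
If $g$ satisfies \eqref{sign}, then $Tg\equiv0$.
\end{lemma}

\begin{proof}
The trajectories of $W$ are horizontal and have bounded speed. Hence its flow $F_t$ is complete, and $|F_t(B)|\le C_B(1+|t|)^4$ for every ball $B$. By \eqref{Wid}, $Tg$ is nondecreasing along trajectories, and
\[
|F_t(B)|=\int_B\exp\Big(\int_0^tTg(F_r(x))\,dr\Big)dx .
\]
If $Tg\ge c>0$ on a ball $B$, then $|F_t(B)|\ge e^{ct}|B|$ for $t>0$. If $Tg\le-c<0$ on $B$, then $|F_{-t}(B)|\ge e^{ct}|B|$ for $t>0$. Both contradict the polynomial bound.
\end{proof}

\begin{lemma}\label{ruled}
Suppose that $Tg>0$ in $\h$ and $h=0$ in $\cR$. Let $S$ be a level set of $g$ that meets $\cR$. Then either $\inf_S(|\nh g|+Tg)=0$, or $S=x_*\circ(\R^2\times\{0\})$ for some $x_*\in\h$.
\end{lemma}

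\begin{proof}
Write locally $\tau=(\cos\varphi,\sin\varphi)$, with $\varphi$ of class $C^1$. Then $h=-(\cos\varphi\,X+\sin\varphi\,Y)\varphi$. So $\tau$ is constant along its own integral curves. The curve through $x\in\cR$ is therefore $t\mapsto x\circ(t\tau(x),0)$, for $t$ in the largest interval $I\ni0$ on which this line stays in $\cR$. The function $g$ is constant on it.

\emph{Step 1: the integral curves are rays.} After a translation and a rotation, $x=0$ and $\varphi(0)=0$. For $t\in I$ and small $(x_2,x_3)$,
\[
g(t\cos\varphi,\ x_2+t\sin\varphi,\ x_3+2tx_2\cos\varphi)=g(0,x_2,x_3),\qquad\varphi=\varphi(0,x_2,x_3).
\]
Let $n(t)$ and $p(t)$ be the values of $Yg$ and $Tg$ at $(t,0,0)$. On $I$ we have $n=|W|>0$, $\partial_3g=-p/4$ and $\partial_2g=n-tp/2$. Differentiating the identity in $x_2$ and $x_3$, and writing $\varphi_j=\partial_j\varphi(0)$, we get
\[
(1+t\varphi_2)\Big(n-\frac{tp}2\Big)-\frac{tp}2=n(0),\qquad p-4t\varphi_3\Big(n-\frac{tp}2\Big)=p(0).
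\]
Elimination gives
\begin{equation}\label{poly}
Dn=N,\qquad Dp=N'\qquad\text{on }I,
\end{equation}
where
\[
D=1+\varphi_2t-2\varphi_3t^2,\qquad N=n(0)+p(0)t+\frac k2t^2,\qquad k=p(0)\varphi_2+4n(0)\varphi_3 .
\]
Thus $N'=(p/n)N$, and $N$ is positive and increasing on $I$. At a finite endpoint of $I$ we have $n=0$, hence $N=0$. So $I$ has no finite right endpoint. Also $I\ne\R$, since no polynomial of degree at most two is positive and increasing on $\R$. Hence $I=(t_*,\infty)$, and the curve is a ray that starts at a characteristic point. If $m\in\{1,2\}$ is the multiplicity of the root $t_*$ of $N$, then $n=pN/N'$ gives
\begin{equation}\label{eig}
\lim_{t\downarrow t_*}\frac{n(t)}{t-t_*}=\frac{p(t_*)}m>0 .
\end{equation}

\emph{Step 2: the rays extend to lines.} Let $x_*$ be characteristic. Define the $2\times2$ matrix $A$ by $W(x_*\circ(e,0))=Ae+o(|e|)$. Suppose $Ae\ne0$. By Step~1, $g$ is constant on the forward half-line from $x_*\circ(\eps e,0)$ for small $\eps>0$, and the direction of this half-line tends to $Ae/|Ae|$. Letting $\eps\to0$, we find that
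\begin{equation}\label{range}
g\text{ is constant on }x_*\circ(\operatorname{Ran}A\times\{0\}).
\end{equation}
If a ray with direction $\tau_0$ starts at $x_*$, then $A\tau_0=c\tau_0$ with $c>0$, by \eqref{eig}. So $g$ is constant on the whole line $x_*\circ(t\tau_0,0)$, and $W$ is parallel to $\tau_0$ along it. For small $t<0$, $W=ct\tau_0+o(t)$ is a negative multiple of $\tau_0$. By Step~1, the opposite ray is therefore an integral curve too.

Thus each point of $\cR$ lies on a line with direction $\tau$ that is contained in a level set. This line has exactly one characteristic point, and at that point its direction belongs to $\operatorname{Ran}A$.

\emph{Step 3: conclusion.} Apply Step~1 at a point of $S\cap\cR$, and suppose first that $k=0$. If $\varphi_3=0$, then $\varphi_2=0$, and $n=n(0)+p(0)t$ is unbounded, which is excluded. So $D$ has degree two, and \eqref{poly} gives $n(t),p(t)\to0$ as $t\to\infty$. This is the first alternative.

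Suppose now that $k\ne0$. The number $k$ is the derivative of $\varphi$ along $p(0)\partial_2+4n(0)\partial_3$, which is tangent to $S$. Hence $S$ contains two lines as in Step~2 with independent directions. Their projections to the $z$-plane meet. Since $Tg>0$, the set $S$ is a graph over a subset of that plane, so the lines themselves meet at a point $x_*$. There $\nh g$ is orthogonal to both directions. So $x_*$ is the characteristic point of both lines, and $\operatorname{Ran}A=\R^2$. By \eqref{range}, $S$ contains $x_*\circ(\R^2\times\{0\})$. This plane is a graph over all of $\R^2$, so it equals $S$.
\end{proof}

\section{Applications to entire stable solutions}

From now on constants may depend on $v$, $f$ and $s$.

\subsection{Proof of Theorem~\ref{thmB}}

We write $Q(\cdot,\cdot)$ for the bilinear form associated with $Q$.

If $v$ is vertically monotone, put $g=|Tv|$. If $v$ is a layer, put $g=q'(e\cdot z)$. In both cases $g$ is a positive bounded Lipschitz solution of $Lg=f'(v)g$. The pointwise Picone inequality gives
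\[
\int f'(v)\xi^2=\cB(g,\xi^2/g)\le\cB(\xi,\xi),
\]
so $v$ is stable.

Conversely, let $v$ be stable. Choose $\psi$ with $\psi=1$ on $B_1$, and for $R\ge1$ let $\xi_R$ be the test function in \eqref{contact}. The $\xi_R$ are uniformly bounded, and $\xi_R=Tv$ on $B_R$. Since $v$ is bounded and Lipschitz, $\cD(v;B_{2R})\le CR^4$. Theorem~\ref{thmA} gives
\[
Q(\xi_R)\le C\qquad\text{for all }R\ge1 .
\]

Let $\xi$ be a fixed test function. By Lemma~\ref{reg}, $Q(Tv,\xi)=0$. So for large $R$,
\[
Q(\xi_R,\xi)=\cB(\xi_R-Tv,\xi).
\]
Since $\xi_R-Tv$ is uniformly bounded and vanishes on $B_R$, this is $O(R^{-2s})$ if $s<1$, and it is zero if $s=1$. Given an integer $N$, we can thus choose successively $N\le R_1<\dots<R_N$ with $|Q(\xi_{R_i},\xi_{R_j})|\le1/N$ for $i\ne j$. The average $\zeta_N=N^{-1}\sum_i\xi_{R_i}$ satisfies
\begin{equation}\label{null}
\zeta_N=Tv\ \text{ on }B_N,\qquad Q(\zeta_N)\le C/N .
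\end{equation}

Let $s<1$. Stability gives
\[
0\le Q(|\zeta_N|)=Q(\zeta_N)-4\iint\zeta_N^+(x)\zeta_N^-(x')K(x^{-1}\circ x')\,dx\,dx' .
\]
By \eqref{null} and Fatou's lemma, $(Tv)^+(x)(Tv)^-(x')=0$ for all $x,x'$. So $Tv$ does not change sign. By Lemma~\ref{reg} the equation for $Tv$ holds pointwise. If $Tv(x_0)=0$, it gives $\int Tv(x_0\circ w)K(w)\,dw=0$, and hence $Tv\equiv0$.

Let $s=1$. Then $Q(\zeta_N^+)+Q(\zeta_N^-)=Q(\zeta_N)$, and both terms are nonnegative. The Cauchy--Schwarz inequality for $Q$ gives $Q(\zeta_N^\pm,\xi)\to0$ for each test function $\xi$. So $(Tv)^\pm$ are nonnegative weak solutions of $-\Dh g=f'(v)g$. By the Harnack inequality for equations with bounded potential \cite{CGL}, each of them is positive everywhere or vanishes identically.

In both cases $v$ is vertically monotone or $Tv\equiv0$. Lemma~\ref{planar} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thmC}}

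If (a) holds, the normal $\nu$ of $v$ is constant where it is defined. This gives (b) and (c). In fact $u$ does not depend on $x_3$, so \eqref{sign} then holds for every $y$.

Suppose that (a) fails. By Theorem~\ref{thmB}, $v$ is vertically monotone. Then $Tu(\cdot,y)=(Tv)_y$ has a strict sign as well, so (c) fails by Lemma~\ref{flow}.

It remains to show that (b) fails. Suppose that it holds. Replacing $v$ by $-v$ and $f(t)$ by $-f(-t)$ if necessary, we may assume $Tv>0$. The set $\cR=\{\nh v\ne0\}$ is dense, because $T=[X,Y]$. By Lemma~\ref{reg}, $f(v)\not\equiv0$. So there is an open interval of values $\lambda\in v(\cR)$ with $f(\lambda)\ne0$.

Fix such a $\lambda$. Suppose that $v(x^j)=\lambda$ and $(|\nh v|+Tv)(x^j)\to0$. A subsequence of $v(x^j\circ\cdot)$ converges in $C^1_{\rm loc}$ to a stable solution whose full gradient vanishes at the origin. By Theorem~\ref{thmB} the limit is the constant $\lambda$, which contradicts $f(\lambda)\ne0$.

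By Lemma~\ref{ruled}, all these level sets are therefore affine planes of the form $x_*\circ(\R^2\times\{0\})$. They are disjoint, hence parallel. After a translation one of them is $\{x_3=0\}$, and then $v(z,x_3)=v(0,x_3)$ for all $z$ and small $|x_3|$. Thus $|\nh v(z,0)|=2|z|\,|\partial_3v(0)|$ is unbounded. This contradicts Lemma~\ref{reg}. \qed

\subsection{Proof of Theorem~\ref{thmD}}

Let $\alpha=\inf v<\beta=\sup v$, and normalize $G$ so that $\min_{[\alpha,\beta]}G=0$. For $R\ge2$, $\Lambda(R)$ is comparable to $R^3\int_0^R(1+t)^{-2s}dt$. We first show that $v$ is a minimizer.

\begin{lemma}\label{min}
The constants $\alpha$ and $\beta$ are locally uniform limits of translates of $v$, and $f$ and $G$ vanish at both. If $w$ is Lipschitz, $\alpha\le w\le\beta$, and $w=v$ outside a ball $\Omega$, then $E(v;\Omega)\le E(w;\Omega)$. Moreover,
\begin{equation}\label{upper}
E(v;B_R(x))\le C\Lambda(R)\qquad\text{for all }x\in\h,\ R\ge2 .
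\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{thmB}, vertical translates of $v$ increase continuously to $\overline v(z)=\sup_{x_3}v(z,x_3)$. By Lemma~\ref{planar}, $\overline v$ is either the constant $\beta$ or a layer, whose translates in turn increase to $\beta$. Hence $\beta$ is a limit of translates of $v$, and $f(\beta)=0$. Moreover, for each $\eps>0$ there are bounded solutions
\[
v=v^0\le v^1\le\dots\le v^n=\beta\quad\text{with}\quad v^{j+1}-v^j\le\eps\ \text{ in }\Omega .
\]

Suppose first that $w\ge v$, and put $w^j=\min\{w,v^j\}$. Then $w^0=v$, $w^n=w$ and $\min\{w^{j+1},v^j\}=w^j$. Also $\max\{w^{j+1},v^j\}=v^j+\xi^j$, where $\xi^j$ vanishes outside $\Omega$ and $0\le\xi^j\le v^{j+1}-v^j$. By \eqref{submod} and \eqref{expand},
\[
E(w^{j+1};\Omega)-E(w^j;\Omega)\ge E(v^j+\xi^j;\Omega)-E(v^j;\Omega)\ge-C\eps\int_\Omega(v^{j+1}-v^j).
\]
Summing over $j$ and letting $\eps\to0$ gives $E(w;\Omega)\ge E(v;\Omega)$. The statements about $\alpha$ and the case $w\le v$ are symmetric. The general case follows from \eqref{submod} applied to $v$ and $w$.

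For \eqref{upper}, translate so that $x=0$, and choose $m\in[\alpha,\beta]$ with $G(m)=0$. Compare $v$ with $w=v+(m-v)\min\{1,(R-\rho)^+\}$. This function is uniformly Lipschitz and equals $m$ on $B_{R-1}$. Its potential energy in $B_R$ is $O(R^3)$, and so is its Dirichlet energy if $s=1$. If $s<1$, then for $x\in B_R$,
\[
\int|w(x)-w(x')|^2K(x^{-1}\circ x')\,dx'\le C(1+R-\rho(x))^{-2s}.
\]
Integration gives \eqref{upper}. Passing to the limit along translates, we get $G(\beta)|B_R|\le C\Lambda(R)=o(R^4)$. So $G(\beta)=0$, and likewise $G(\alpha)=0$.
\end{proof}

By Lemma~\ref{reg}, $G$ is not identically zero on $[\alpha,\beta]$. Fix a component $(\alpha_0,\beta_0)$ of $\{G>0\}\cap[\alpha,\beta]$. Each of its endpoints is $\alpha$, $\beta$ or an interior minimum point of $G$. Hence
\begin{equation}\label{wells}
f(\alpha_0)=f(\beta_0)=G(\alpha_0)=G(\beta_0)=0 .
\end{equation}

The following inequality will be used twice. For $\alpha_0<\lambda_1<\lambda_2<\beta_0$ put $\Theta(t)=\min\{(t-\lambda_1)^+,\lambda_2-\lambda_1\}$. Let $g$ be Lipschitz with values in $[\alpha,\beta]$. Where $\lambda_1<g_y<\lambda_2$, the quantity $G(g)+|g_y-g|^2$ is bounded below by a positive constant. By the Cauchy--Schwarz inequality, for $A\subset\h$ and $\ell>1$,
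\begin{multline}\label{CSineq}
\Big(\int_1^\ell y^{-2s}\int_A|\nh\Theta(g_y)|\,dx\,dy\Big)^2\le C\Big(\int_1^\ell\!\int_Ay^{1-2s}|\nh g_y|^2\,dx\,dy\Big)\\
\times\Big(\int_AG(g)\,dx+\int_1^\ell\!\int_Ay^{-1-2s}|g_y-g|^2\,dx\,dy\Big).
\end{multline}
Given $\eps\in(0,1/2)$, we take $\ell(r)=\eps r$ if $s<1/2$, $\ell(r)=\sqrt r$ if $s=1/2$, and $\ell(r)=2$ if $s>1/2$. For $r$ large, depending on $\eps$,
\begin{equation}\label{ell}
\ell(r)\le\frac r2,\qquad\ell(r)^{2s}\Lambda(r)\le\eps^{2s}r^4,\qquad r^3\int_1^{\ell(r)}y^{-2s}dy\ge c_\eps\Lambda(r).
\end{equation}

\begin{lemma}\label{density}
For each $\lambda\in(\alpha_0,\beta_0)$ there is $c>0$ such that $\{v>\lambda\}\cap B_R$ and $\{v<\lambda\}\cap B_R$ have measure at least $cR^4$ for all large $R$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat the first set. After adding a constant to $v$, we may assume $\alpha_0=0$. For a test function $g$ with values in $[0,\beta]$, put $\cJ(g)=\cB(g,g)+\int G(g)$.

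\emph{Step 1: a lower bound.} We claim that there are $c,r_0>0$ such that
\begin{equation}\label{iso}
|\{g>\lambda\}|\ge r^4\ \text{ and }\ r\ge r_0\quad\Longrightarrow\quad\cJ(g)\ge c\Lambda(r).
\end{equation}
We may assume $\cJ(g)\le\Lambda(r)$. Fix $0<\lambda_1<\lambda_2<\lambda$. By \eqref{spec} and \eqref{ell}, $\|g_y-g\|_2^2\le C\eps^{2s}r^4$ for $y\le\ell(r)$. For a small fixed $\eps$, this gives $|\{g_y>\lambda_2\}|\ge r^4/2$. Since $g_y$ tends to zero at infinity, $\Theta(g_y)$ is a test function, and \eqref{sob} gives $\int|\nh\Theta(g_y)|\ge cr^3$. Now \eqref{CSineq} with $A=\h$, together with \eqref{spec} and \eqref{ell}, yields $c\Lambda(r)^2\le\cJ(g)^2$.

\emph{Step 2: an upper bound.} Fix a smooth $\chi:\R\to[0,\beta]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=\beta$ on $[1,\infty)$. For $R\ge2$ and $r\in[R,2R]$ put
\[
\Psi=\chi(\rho-r),\qquad g=(v-\Psi)^+ .
\]
The horizontal derivatives of $\Psi$ up to order two are uniformly bounded, and $\Psi$ is locally constant off the shell $\{r\le\rho\le r+1\}$. Hence $|L\Psi|\le C(1+|r-\rho|)^{-2s}$. Moreover,
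\[
\cB(v,g)=\cB(v-\Psi,g)+\cB(\Psi,g)\ge\cB(g,g)+\int gL\Psi .
\]
Comparing $v$ with $v-g=\min\{v,\Psi\}$ by Lemma~\ref{min}, we obtain
\[
\frac12\cB(g,g)+\int_{\{g>0\}}G(v)\le\int g|L\Psi|+\int_{\{g>0\}}G(\Psi).
\]
On $B_r$ we have $g=v^+$ and $G(\Psi)=0$. On the rest of $\{g>0\}$, which lies in the shell, both $G(\Psi)$ and $G(g)$ are at most $Cv^+$. Therefore
\[
\cJ(g)\le C\int_{B_{4R}}v^+(1+|r-\rho|)^{-2s}.
\]
Averaging in $r$, we find $r\in[R,2R]$ for which $\cJ(g)\le C\Lambda(R)R^{-4}\int_{B_{4R}}v^+$.

Put $\mu(R)=R^{-4}|\{v>\lambda\}\cap B_R|$. For each $\kappa>0$ we have $v^+\le\kappa+C_\kappa G(v)+\beta\mathbf 1_{\{v>\lambda\}}$. By \eqref{upper}, it follows that
\begin{equation}\label{comp}
\cJ(g)\le C\Lambda(R)\big(\mu(4R)+o(1)\big)\qquad\text{as }R\to\infty .
\end{equation}
The constant and the $o(1)$ are uniform over all translates of $v$.

\emph{Step 3: iteration.} Let $\theta\in(0,1)$ and suppose that $\mu(R)\ge\theta^4$. The function $g$ of Step~2 then has $|\{g>\lambda\}|\ge(\theta R)^4$. For $R\ge\theta^{-2}$ we have $\Lambda(\theta R)\ge\frac12\theta^{4-s}\Lambda(R)$. So \eqref{iso} and \eqref{comp} give, for $R$ large depending on $\theta$,
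\[
\theta^{4-s}\le C_0\,\mu(4R)+o(1),
\]
with $C_0$ independent of $\theta$. Fix $\theta$ with $\theta^{-s}\ge2C_0$ and $\theta^4\le|B_1|$. Then there is $R_0$ such that, for every translate of $v$ and every $R\ge R_0$,
\[
\mu(R)\ge\theta^4\quad\Longrightarrow\quad\mu(4R)\ge\theta^4 .
\]
By Lemma~\ref{min}, some translate of $v$ exceeds $\lambda$ on all of $B_{R_0}$. For this translate, $\mu(4^jR_0)\ge\theta^4$ for all $j\ge0$. A fixed change of centre affects only the constant, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $\chi_R$ be a dilated cut-off that equals $1$ on $B_{2R}$ and is supported in $B_{3R}$. By \eqref{upper},
\[
\cB(\chi_Rv,\chi_Rv)\le C\cD(v;B_{3R})+CR^{4-2s}\le C\Lambda(R).
\]
So \eqref{spec} controls the lifting of $\chi_Rv$. By \eqref{Pdecay}, on $B_R\times(0,R)$ the lifting of $(1-\chi_R)v$ is $O((y/R)^{2s})$ and its horizontal gradient is $O(1/R)$; for $s=1$ it vanishes there. Adding the two parts gives
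\begin{gather}
\int_0^R\!\int_{B_R}\big(y^{1-2s}|\nh v_y|^2+y^{-1-2s}|v_y-v|^2\big)\,dx\,dy\le C\Lambda(R),\label{U1}\\
\int_{B_R}|v_y-v|^2\le Cy^{2s}\Lambda(R)\qquad\text{for }y\le R.\label{U2}
\end{gather}
The upper bound for $\eta$ follows from \eqref{U1}.

For the lower bound, fix $\alpha_0<\lambda_0<\lambda_1<\lambda_2<\lambda_3<\beta_0$, and put
\[
A_R'=\overline{B_{R/4}}\cap\{|z|\ge2\kappa R\},\qquad A_R=B_{R/2}\cap\{|z|>\kappa R\}.
\]
By Lemma~\ref{density}, we can fix $\kappa>0$ so small that $\{v<\lambda_0\}$ and $\{v>\lambda_3\}$ both meet $A_R'$ in measure at least $cR^4$, for all large $R$. By \eqref{U2} and \eqref{ell} with $\eps$ small, the same holds, with $c/2$, for $\{v_y<\lambda_1\}$ and $\{v_y>\lambda_2\}$ when $y\le\ell(R)$. The set $A_R$ is connected, so \eqref{poinc} gives
\[
\int_{A_R}|\nh\Theta(v_y)|\ge cR^3\qquad\text{for }1<y<\ell(R).
\]
Apply \eqref{CSineq} with $g=v$ and $A=A_R$. Its left-hand side is at least $c\Lambda(R)^2$, by \eqref{ell}. Its last factor is at most $C\Lambda(R)$, by \eqref{upper} and \eqref{U1}. Hence
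\[
\int_1^{\ell(R)}\!\int_{A_R}y^{1-2s}|\nh v_y|^2\,dx\,dy\ge c\Lambda(R).
\]
On this region $\rho^2+y^2<R^2$ and $|z|>\kappa R$. Therefore $\eta(R)\ge cR^2\Lambda(R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmE}}

By Theorems~\ref{thmB} and \ref{thmC}, a solution as in (iii) is stable and does not have $h\equiv0$. In particular (iii) implies (i). By \eqref{wells}, (i) implies (ii).

Assume (ii), and normalize $G(\alpha)=G(\beta)=0$. Outside $[\alpha,\beta]$, replace $G$ by its quadratic Taylor polynomials at $\alpha$ and $\beta$. Then $G\ge0$ on $\R$. This change is harmless, because our solution will take values in $[\alpha,\beta]$. Fix $\lambda\in(\alpha,\beta)$ with $f(\lambda)\neq0$. Fix also a smooth function $b=b(x_3)$ with values in $[\alpha,\beta]$, equal to $\alpha$ for $x_3\le-1$ and to $\beta$ for $x_3\ge1$.

\emph{Step 1: symmetric minimizers in cylinders.} For $R\ge2$ and $M\ge R^2$ let $\Omega=\{|z|<R,\ |x_3|<4M\}$. Minimize $E(w;\Omega)$ among the functions $w$ such that $w-b\in L^2$ vanishes outside $\Omega$ and $\cB(w-b,w-b)<\infty$. Truncation at $\alpha$ and $\beta$ does not increase the energy. By the direct method, the minimizers with values in $[\alpha,\beta]$ form a nonempty compact subset of $L^2(\Omega)$. By \eqref{submod}, this set is closed under taking maxima. So its element $w$ of largest integral lies above all the others. In particular $w$ is invariant under rotations.

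\emph{Step 2: locating a transition on the axis.} Fix $R$ and let $M\to\infty$. We claim that $E(b;\Omega)=o(M)$. This is clear for the potential term, and for the Dirichlet term if $s=1$. If $s<1$ and $|z|\le R$, then $|b(x\circ\omega)-b(x)|\le C_R\min\{1,\rho(\omega)\}$. Also $b$ is constant on a ball around $x$ whose radius tends to infinity with $|x_3|$. So $\int|b(x\circ\omega)-b(x)|^2K(\omega)\,d\omega$ is bounded and tends to zero as $|x_3|\to\infty$, uniformly for $|z|\le R$. This proves the claim. Hence $E(w;\Omega)=o(M)$.

Consider the cylinders $Z_t=\{|z|<R+2,\ |x_3-t|<2\}$ with $t\in[M,2M]$. At least $M/4$ of them are pairwise disjoint, and $w=\beta$ on $Z_t\setminus\Omega$. So for some such $t$,
\[
\iint_{Z_t\times Z_t}|w(x)-w(x')|^2K(x^{-1}\circ x')=o(1)\quad(s<1),\qquad\int_{Z_t}|\nh w|^2=o(1)\quad(s=1).
\]
Let $m(t)$ be the mean of $w$ over $B_1((0,0,t))$. Since $w=\beta$ on $Z_t\cap\{|z|>R\}$, we get $m(t)=\beta+o(1)$. For $s<1$ this uses that the kernel is at least $c_R>0$ on $Z_t\times Z_t$, and for $s=1$ it uses \eqref{poinc}. In the same way, $m(t')=\alpha+o(1)$ for some $t'\in[-2M,-M]$. The function $m$ is continuous. So for $M$ large there is $t_R\in[-2M,2M]$ with $m(t_R)=\lambda$.

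\emph{Step 3: passing to the limit.} Put $w_R(z,x_3)=w(z,x_3+t_R)$. Since $B_R((0,0,t_R))\subset\Omega$, this function satisfies the equation and the stability inequality in $B_R$. Let $\chi\in C_0^\infty(\h)$ and let $R$ be large. Testing the equation with $\chi^2w_R$ gives
\[
\cB(\chi w_R,\chi w_R)\le\int f(w_R)\chi^2w_R+\|w_R\|_\infty^2\,\cB(\chi,\chi)\le C_\chi .
\]
Hence a subsequence of $w_R$ converges almost everywhere as $R\to\infty$. By dominated convergence, the limit $v$ is a bounded stable solution of \eqref{eq}. Its mean over $B_1$ is $\lambda$ and $f(\lambda)\ne0$, so it is not constant. It is invariant under rotations, so it is not a layer. By Theorem~\ref{thmB}, it is vertically monotone. \qed

\end{document}
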